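\documentclass{amsart}
\usepackage{amssymb,hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Deltatilde}{\tilde{\Delta}}
\newcommand{\defi}[1]{\textsf{#1}}
\DeclareMathOperator{\ord}{ord}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\title[Rational multisections of conic bundles]{A quadratic lower bound for rational multisections of conic bundles over the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\to\PP^2_{\CC}$ be a standard conic bundle whose discriminant is a very general curve of degree $d$. We prove that every rational multisection has degree greater than $10^{-12}d^2$. We also prove that there is no rational multisection of degree two once $d\geq 9$. The second statement was known for $d\geq18$ and is false for $d=7$.
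\end{abstract}

\maketitle

\section{Introduction}

Unirational varieties are rationally connected, and it is not known whether the converse holds for smooth complex projective varieties. Standard conic bundles $\pi\colon X\to\PP^2$ are among the simplest candidates for a counterexample. When the discriminant has degree $d\leq8$, the threefold $X$ is unirational by work of Koll\'ar and Mella \cite{KM}. Iskovskikh conjectured that it is not unirational when the discriminant is general enough and $d$ is large (see \cite[\S1]{DJR}).

By a criterion of Enriques, $X$ is unirational exactly when $\pi$ has a rational multisection. Diller, Ji and Riedl \cite{DJR} recently excluded rational multisections of degree two for a very general discriminant of degree $d\geq18$. Our main result applies to multisections of every degree.

\begin{thm}\label{thm:main}
Let $\pi\colon X\to\PP^2$ be a standard conic bundle with very general discriminant of degree $d$. If $\pi$ has a rational multisection of degree $n$, then $d<4\cdot10^5\sqrt n$. In particular, $n>10^{-12}d^2$.
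\end{thm}

We have not optimized the constant, and Remark~\ref{rem:small} gives a better one for small $n$. In degree two, a different argument covers every $d$ beyond the range of Koll\'ar and Mella.

\begin{thm}\label{thm:two}
A standard conic bundle over $\PP^2$ with very general discriminant of degree $d\geq9$ has no rational multisection of degree two.
\end{thm}

This fails for $d=7$ (Example~\ref{ex:seven}), so the optimal threshold is $8$ or $9$. We do not decide which. We also do not prove Iskovskikh's conjecture, since Theorem~\ref{thm:main} says nothing once $n$ is large compared with $d^2$.

The closest earlier work is \cite{DJR}, from which we take the idea of playing the rationality of the multisection against Chen's hyperbolicity inequality \cite{Chen}. Before that, Koll\'ar \cite{Kollar} had excluded double sections with a branch curve of small degree. Both arguments use the fact that the branch curve of a double section cannot cross the discriminant transversely, and this is no longer true in higher degree. In its place we apply the Hodge index theorem to the fiber product of the multisection with itself. Kulikov \cite{Kulikov} used the index theorem on fiber products of generic covers to study Chisini's conjecture; here the covers may have arbitrary singularities and monodromy. The proof of Theorem~\ref{thm:two} refines the variational method of Clemens \cite{Clemens} and Xu \cite{Xu}; see also \cite{CRY}.

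In Section~\ref{sec:conic} we express the existence of a multisection in terms of monodromy. Section~\ref{sec:covers} bounds the invariants of a rational cover of $\PP^2$ linearly in the degree of its branch divisor. Section~\ref{sec:hyp} combines these bounds with Chen's inequality, and Section~\ref{sec:mono} proves Theorem~\ref{thm:main}. Section~\ref{sec:double} proves Theorem~\ref{thm:two}.

We work over $\CC$. On normal surfaces we use Mumford's intersection numbers \cite{Mumford}. They satisfy the projection formula and the Hodge index theorem, and they are nonnegative for effective divisors without a common component. Birational pushforward does not decrease self-intersection. The letter $H$ denotes the pullback of a line to any variety mapping to $\PP^2$.

\section{Conic bundles}\label{sec:conic}

Let $\pi\colon X\to\PP^2$ be a standard conic bundle with smooth discriminant $\Delta$ of degree $d$. The lines in the singular fibers are parametrized by a connected \'etale double cover $\Deltatilde\to\Delta$ (see \cite[\S2]{DJR}).

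A \defi{rational cover} is a finite morphism $f\colon\bar S\to\PP^2$ from a normal projective rational surface. It is a \defi{rational multisection} if the base change of $\pi$ to $\bar S$ has a rational section. By Stein factorization, nothing is lost in requiring $f$ to be finite.

Let $f$ be a rational cover of degree $n$. Choose a finite Galois extension of $\CC(\PP^2)$ containing $\CC(\bar S)$, together with a prime divisor over $\Delta$ whose residue field contains $\CC(\Deltatilde)$. Let $\Pi$ be the Galois group, $\Pi_\Delta$ the decomposition group, and $\Pi_0\subset\Pi_\Delta$ the subgroup of index two fixing $\CC(\Deltatilde)$. The cover $f$ corresponds to a transitive $\Pi$-set $\Omega$ with $n$ elements. The quotients of $\Omega$ correspond to the intermediate covers, which are rational by Castelnuovo's theorem. A \defi{block} is a fiber of a quotient map.

The $\Pi_\Delta$-orbits in $\Omega$ correspond to the components of $f^{-1}(\Delta)$. The $\Pi_0$-orbits, which we call \defi{classes}, correspond to the components of $f^{-1}(\Delta)\times_\Delta\Deltatilde$. The group $\Pi_\Delta/\Pi_0$ acts on the classes by an involution $A\mapsto A'$. A component of $f^{-1}(\Delta)$, or a class over it, is \defi{unramified} if that component has multiplicity one in $f^*\Delta$. The following is a componentwise form of \cite[Proposition 2.4]{DJR}.

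\begin{prop}\label{prop:criterion}
If $f$ is a rational multisection and $A$ is an unramified class, then $A'\neq A$.
\end{prop}

\begin{proof}
Let $\Gamma$ be the corresponding component. Over the local ring of $\Gamma$, the total space of the conic bundle is regular. The section therefore meets the closed fiber at a smooth point and singles out one of its two lines. So $\CC(\Deltatilde)$ embeds in $\CC(\Gamma)$ over $\CC(\Delta)$, and $\Gamma\times_\Delta\Deltatilde$ is reducible.
\end{proof}

\section{Rational covers of \texorpdfstring{$\PP^2$}{P2}}\label{sec:covers}

Let $f\colon\bar S\to\PP^2$ be a rational cover of degree $n\geq2$, and let $S\to\bar S$ be the minimal resolution. We also write $f$ for the map $S\to\PP^2$. Let $R\sim K_S+3H$ be its ramification divisor, $\bar R$ the pushforward of $R$ to $\bar S$, and $r_C$ the coefficient of a curve $C$ in $R$. Put $b=R\cdot H$. Adjunction gives $b\geq2n-2>0$.

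Every curve contracted by $f$ lies in $R$. The other components of $R$ are called \defi{horizontal}, and $\sum_C$ denotes a sum over them. For horizontal $C$, put $i_C=C\cdot(R_{\rm red}-C)$.

\begin{lem}\label{lem:numerics}
The divisor $R$ is nef. Each horizontal component satisfies
\[
|C^2|\leq R\cdot C,\qquad 2p_a(C)-2\leq 2R\cdot C-3H\cdot C .
\]
Moreover $\sum_C r_C\,R\cdot C\leq R^2\leq 6b$ and $\sum_C r_Ci_C\leq48b$.
\end{lem}

\begin{proof}
By minimality, $R\cdot E=K_S\cdot E\geq0$ for contracted $E$. A horizontal curve with $R\cdot C<0$ would have $C^2<0$ and $K_S\cdot C<-3$, contrary to adjunction. So $R$ is nef. Also $R^2=K_S^2+6b-9n\leq6b$. For horizontal $C$ we have $-C^2\leq K_S\cdot C+2\leq R\cdot C$ and $r_CC^2\leq R\cdot C$. This proves everything but the last inequality.

Let $E$ be a component of $R$ that is not a contracted $(-2)$-curve. Then $-E^2\leq K_S\cdot E+2\leq3R\cdot E$, so
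\[
\sum_{C\neq E}r_C\,C\cdot E\leq R\cdot E-r_EE^2\leq4r_E\,R\cdot E .
\]
Such curves $E$ contribute at most $24b$ to $\sum r_Ci_C$.

If $E$ is a contracted $(-2)$-curve meeting $C$, then $R\cdot E=0$ gives $r_C\leq2r_E$. For fixed $C$, the sum of $r_C\,C\cdot E$ over these $E$ is thus at most $2C\cdot(R-r_CC)\leq4r_C\,R\cdot C$. This contributes at most another $24b$.
\end{proof}

\subsection{The fiber product}
Let $a$ range over the $\Pi$-orbits of pairs of distinct elements of $\Omega$. Each $a$ corresponds to a component $\bar W_a$ of the normalization of $\bar S\times_{\PP^2}\bar S$. The projections $p_1,p_2\colon\bar W_a\to\bar S$ have degree $n_a=|a|/n$.

\begin{prop}\label{prop:fiber}
There are effective divisors $D_a$ on $\bar W_a$, along which $p_1=p_2$, with the following properties. The divisors $R_a=p_{1*}D_a$ have sum $\bar R$, and $Y_a=D_a-p_1^*R_a/n_a$ satisfies
\[
Y_a\cdot H=0,\qquad \sum_a(-Y_a^2)\leq168b .
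\]
\end{prop}

\begin{proof}
Fix a horizontal $C$ and put $e=r_C+1$. We construct a blowup $S'\to S$ on which the strict transform $C'$ is smooth and satisfies
\begin{equation}\label{eq:selfint}
-C'^2\leq11R\cdot C+i_C ,
\end{equation}
and such that near each point of $C'$ the map to $\PP^2$ has the form
\begin{equation}\label{eq:normalform}
(u,v)\longmapsto(u^k,\ t_0(u)+u^lv^e),\qquad C'=\{v=0\}.
\end{equation}

First blow up the singular points of $C$, of multiplicities $m_j\geq2$, to obtain a smooth curve $C_1$. Let $Z$ be the sum of the other components of the new ramification divisor. Then
\[
-C_1^2+Z\cdot C_1\leq-C^2+i_C+\sum m_j(m_j+1)\leq -C^2+i_C+6p_a(C)\leq7R\cdot C+i_C .
\]
For $q\in C_1$, take general affine coordinates $(s,t)$ centered at $f(q)$ and put $k_q=\ord_q(s|_{C_1})$. Riemann--Hurwitz for a general projection to $\PP^1$ gives
\[
\sum(k_q-1)\leq2p_a(C)-2+2H\cdot C\leq2R\cdot C .
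\]
Now blow up $(Z\cdot C_1)_q+2(k_q-1)$ times at $q$, following the strict transform of $C_1$. This gives $S'$ and \eqref{eq:selfint}.

When this number of blowups is nonzero, it is at least $(Z\cdot C_1)_q$ and at least $k_q$. So in all cases there are coordinates on $S'$ at $q$ in which $C'=\{v=0\}$, $s=u^k$, and the Jacobian vanishes only along $uv=0$. Then $\partial t/\partial v$ is a unit times $u^lv^{e-1}$. Integrating and changing $v$ by a unit gives \eqref{eq:normalform}.

For each $e$-th root of unity $\zeta\neq1$, the maps $v\mapsto\zeta v$ glue to an automorphism over $\PP^2$ of a neighborhood of $C'$. Its graph is a section, over that neighborhood, of the normalization of $S'$ in $\CC(\bar W_a)$, for a unique $a$. This section is an open embedding, so it carries $C'$ to a curve of self-intersection $C'^2$. Distinct $\zeta$ give distinct curves. Push these curves forward to the normalization $W_a$ of $S$ in $\CC(\bar W_a)$. Let $D_a^\circ$ be the sum, over all $C$ and $\zeta$, of those lying on $W_a$.

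Write $R_a^\circ=p_{1*}D_a^\circ=\sum_C r_{C,a}C$. Then $r_{C,a}\leq n_a$ and $\sum_ar_{C,a}=r_C$. Hence
\[
-(D_a^\circ)^2\leq\sum_Cr_{C,a}(11R\cdot C+i_C),\qquad
\frac{(R_a^\circ)^2}{n_a}\leq\sum_Cr_{C,a}(R\cdot C+i_C).
\]
The sum of the two left sides is $-(D_a^\circ-p_1^*R_a^\circ/n_a)^2$. By Lemma~\ref{lem:numerics}, the total over $a$ is at most $72b+96b$. Let $D_a$ be the pushforward of $D_a^\circ$ to $\bar W_a$. The required bound follows, and $Y_a\cdot H=0$ because $p_{1*}Y_a=0$.
\end{proof}

\section{Hyperbolicity and ramification}\label{sec:hyp}

From now on $\Delta$ is very general. Chen \cite[Theorem 1.7]{Chen} proved that for every integral plane curve other than $\Delta$, with normalization $h\colon C\to\PP^2$,
\begin{equation}\label{eq:chen}
2g(C)-2+\#h^{-1}(\Delta)\geq(d-4)\,H\cdot C .
\end{equation}
By Riemann--Hurwitz, the same holds for every nonconstant map from a smooth projective curve whose image is not $\Delta$.

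Keep the notation of Section~\ref{sec:covers}. Call a point of $f^{-1}(\Delta)\subset S$ \defi{good} if it lies on no contracted curve and the divisor $f^*\Delta$ is smooth there. For a sum $\Gamma$ of unramified components, put
\[
\gamma(\Gamma)=\sum_{p\text{ good}}(R\cdot\Gamma)_p .
\]
At a good point, $(R\cdot\Gamma)_p$ is the order of ramification of $\Gamma\to\Delta$.

\begin{lem}\label{lem:good}
The sum $\Gamma_{\rm un}$ of all unramified components has $\gamma(\Gamma_{\rm un})\geq(d-74)b$.
\end{lem}

\begin{proof}
Let $C$ be horizontal, of geometric genus $g$. We claim that good points account for all but $4R\cdot C+2H\cdot C+i_C$ of the intersection number $C\cdot f^*\Delta$. If $f(C)=\Delta$, then Riemann--Hurwitz gives $dH\cdot C\leq2g-2+3H\cdot C\leq2R\cdot C$, which suffices.

Otherwise let $m_q$ be the order of $f^*\Delta$ at a point $q$ of the normalization of $C$ lying over $\Delta$. By \eqref{eq:chen},
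\[
\sum(m_q-1)\leq2g-2+4H\cdot C\leq2R\cdot C+H\cdot C .
\]
If the image of $q$ is not good, then either $m_q\geq2$ or $q$ is one of at most $i_C$ points over contracted curves. The claim follows. Multiply by $r_C$ and sum: the total loss is at most $24b+2b+48b$.
\end{proof}

\subsection{The index theorem}
For a class $A$ and an orbit $a$, let $\theta_{A,a}$ be the proportion of the pairs $(x,y)\in a$ with $x\in A$ for which $y\notin A$. Put $s_{A,a}=(1-\theta_{A,a})n_a$. As $A$ is a $\Pi_0$-orbit, each element of $A$ is the first entry of exactly $s_{A,a}$ pairs in $a\cap(A\times A)$, and the second entry of exactly as many.

\begin{prop}\label{prop:hodge}
Let $\mathcal A$ be a set of unramified classes, stable under $A\mapsto A'$, and let $\Gamma$ be the sum of the corresponding components. Suppose that for every $A\in\mathcal A$ all the $\theta_{A,a}$ are positive and
\[
\sum_a s_{A,a}/\theta_{A,a}^2\leq\lambda^2 .
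\]
Then $\gamma(\Gamma)\leq232\lambda b$.
\end{prop}

\begin{proof}
Extend $\Deltatilde\to\Delta$ to an \'etale double cover of a tubular neighborhood of $\Delta$, and pull all our surfaces back to it. We divide intersection numbers on these pullbacks by two, so that they agree with the usual ones for divisors coming from below. Write $\Theta$ for the pullback of the divisor $\Deltatilde$, so that $\Theta\cdot Q=dH\cdot Q$ for compact curves $Q$.

Each unramified class $A$ now gives a compact curve $\Gamma_A$ over $\bar S$. Write $R_a\cdot\Gamma_A=\gamma_{A,a}+\beta_{A,a}$, where $\gamma_{A,a}$ is the contribution of the good points. Both terms are nonnegative. Let $\gamma_A$ and $\beta_A$ be their sums over $a$. Since $R$ is nef, $\bar R\cdot\Gamma_{\rm un}\leq db$, and Lemma~\ref{lem:good} gives
\begin{equation}\label{eq:beta}
\sum_A\beta_A\leq74b .
\end{equation}
Let $\Gamma_A^\circ$ be the strict transform over $S$. Adjunction and Riemann--Hurwitz give
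\[
\Gamma_A^2\geq(\Gamma_A^\circ)^2\geq(d-3)H\cdot\Gamma_A+\gamma_A-K_S\cdot\Gamma_A^\circ .
\]
Therefore
\begin{equation}\label{eq:nu}
\Gamma_A\cdot(\Theta-\Gamma_A)\leq R\cdot\Gamma_A^\circ-\gamma_A\leq\beta_A .
\end{equation}

Let $Q_{A,a}$ be the sum of the curves over $\bar W_a$ that both projections send to $\Gamma_A$. These curves have multiplicity one in $\Theta$, and $p_{1*}Q_{A,a}=p_{2*}Q_{A,a}=s_{A,a}\Gamma_A$. The divisor $p_1^*(\Theta-\Gamma_A)+p_2^*(\Theta-\Gamma_A)$ contains $\Theta-Q_{A,a}$ and has no component in common with $Q_{A,a}$. So \eqref{eq:nu} gives
\[
Q_{A,a}\cdot(\Theta-Q_{A,a})\leq2s_{A,a}\beta_A .
\]

The divisor $Z_a=\sum_{A\in\mathcal A}Q_{A,a}/\theta_{A,a}$ is invariant under the covering involution, so it descends to $\bar W_a$. Since $\sum_AQ_{A,a}\leq\Theta$, we have
\[
\frac{(Z_a\cdot H)^2}{H^2}\leq\sum_{A\in\mathcal A}\frac{Q_{A,a}\cdot\Theta}{\theta_{A,a}^2},\qquad
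Z_a^2\geq\sum_{A\in\mathcal A}\frac{Q_{A,a}^2}{\theta_{A,a}^2},
\]
the first inequality by Cauchy--Schwarz. As $Y_a\cdot H=0$, the Hodge index theorem yields
\[
(Y_a\cdot Z_a)^2\leq(-Y_a^2)\sum_{A\in\mathcal A}2s_{A,a}\beta_A/\theta_{A,a}^2 .
\]
By Cauchy--Schwarz, Proposition~\ref{prop:fiber} and \eqref{eq:beta},
\begin{equation}\label{eq:upper}
\sum_aY_a\cdot Z_a\leq\sqrt{168\cdot148}\,\lambda b\leq158\lambda b .
\end{equation}

On the other hand, suppose $p_1$ sends a point of $D_a$ to a good point of $\Gamma_A$. Then so does $p_2$, and hence $\Theta=Q_{A,a}$ near that point. Thus $D_a\cdot Q_{A,a}\geq\gamma_{A,a}$, and
\[
Y_a\cdot Q_{A,a}\geq\gamma_{A,a}-(1-\theta_{A,a})(\gamma_{A,a}+\beta_{A,a})
=\theta_{A,a}\gamma_{A,a}-(1-\theta_{A,a})\beta_{A,a}.
\]
If $\theta_{A,a}<1$, then $s_{A,a}\geq1$, so $1/\theta_{A,a}\leq\lambda$. Hence $\sum_aY_a\cdot Z_a\geq\gamma(\Gamma)-74\lambda b$. Comparing with \eqref{eq:upper} finishes the proof.
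\end{proof}

\subsection{A measure on the sheets}
We will need to compare a cover with its intermediate covers, whose ramification divisors are different. To do so, fix a birational map $\PP^2\dashrightarrow\bar S$ and let $M$ be the image of a general line. We also write $M$ for its pushforward to an intermediate cover or to a resolution of one. On a resolution, $M$ is a free rational curve, so it is nef and $K\cdot M<0$.

Give a component $\Gamma$ of multiplicity $e$ in $f^*\Delta$ the mass $m(\Gamma)=e\,\Gamma\cdot M/H\cdot M$, and spread this mass evenly over the corresponding $\Pi_\Delta$-orbit. This defines a measure $m$ of total mass $d$ on $\Omega$, and likewise on each quotient of $\Omega$. By the projection formula, these measures are compatible with pushforward. The next lemma applies equally to each intermediate cover of degree at least two, with its own $\gamma$ and $b$.

\begin{lem}\label{lem:RR}
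Let $\Gamma$ be a sum of unramified components, and let $u\geq3$. If $\gamma(\Gamma)\geq(d-u)b$, then $m(\Gamma)\geq d-u-1$.
\end{lem}

\begin{proof}
Let $t$ be the largest integer less than $d-u$. We may assume $t\geq0$. Regard $\Gamma$ as its strict transform on $S$, of degree $n_1\leq n$ over $\Delta$. Then $\Gamma\cdot(K_S+\Gamma)\geq\gamma(\Gamma)+d(d-3)n_1$, so Riemann--Roch gives
\begin{align*}
2\chi(K_S+\Gamma-tH)-2&\geq\gamma(\Gamma)-tb+n_1(d^2-3d-2td)+n(t^2+3t)\\
&\geq n_1(d-t)(d-t-3)\geq0 .
\end{align*}
Since $R$ is nef and $R\cdot\Gamma\geq\gamma(\Gamma)>tb$, the class $tH-\Gamma$ is not effective. By Serre duality, $K_S+\Gamma-tH$ is effective. Intersecting with $M$ gives $\Gamma\cdot M\geq tH\cdot M$ on $S$, and the intersection number on $\bar S$ is at least as large.
\end{proof}

\section{Monodromy}\label{sec:mono}

Suppose $|\Omega|>1$. Call a class \defi{thin} if it contains at most half of every block with more than one element, including the block $\Omega$. We first check that Proposition~\ref{prop:hodge} applies to thin classes, whatever the group $\Pi$.

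\begin{lem}\label{lem:thin}
If $A$ is thin, then every $\theta_{A,a}$ is positive and $\sum_as_{A,a}/\theta_{A,a}^2\leq150^2|A|$.
\end{lem}

\begin{proof}
Define a $\Pi$-invariant pseudometric on $\Omega$ by
\[
\theta(x,y)=\frac{n}{2|A|}\cdot\frac{\#\{g\in\Pi:\text{exactly one of }gx,gy\text{ lies in }A\}}{|\Pi|}.
\]
It equals $\theta_{A,a}$ on $a$. Let $B(x,r)$ be the closed ball, and $V(r)$ its cardinality. For $x\in A$ we have
\begin{equation}\label{eq:ball}
|B(x,r)\setminus A|\leq rV(r),\qquad\sum_y(1-\theta(x,y))=|A| .
\end{equation}

We claim that $V(r)\leq6rV(3r)$ whenever $V(r)>1$. Join two points when their distance is at most $r$. The components of this graph are blocks with more than one element. On a component meeting $A$, the function $u(z)=|B(z,r)\cap A|/V(r)$ has average at most $1/2$, since $A$ is thin. So some path starting in $A$ reaches a point with $u\leq1/2$. Let $z$ be the first such point on the path. Either $z\in A$, or its predecessor has $u>0$. In both cases $z$ is within $2r$ of some $x\in A$. Thus
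\[
V(r)/2\leq|B(z,r)\setminus A|\leq|B(x,3r)\setminus A|\leq3rV(3r),
\]
as claimed. In particular $V(0)=1$, so every $\theta_{A,a}$ is positive.

The sum to be bounded is $\sum_{y\neq x}(1-\theta(x,y))/\theta(x,y)^2$. By \eqref{eq:ball}, the terms with $\theta>1/100$ contribute at most $10^4|A|$, and $V(0.03)\leq|A|/0.97$. Put $r_j=3^{-j}/100$ for $j\geq0$. If $V(r_j)>1$, the claim gives $V(r_j)\leq0.06^{j+1}V(0.03)$. So the terms with $r_{j+1}<\theta\leq r_j$ contribute at most $10^4\cdot0.54^{j+1}|A|/0.97$. The total is less than $22500|A|$.
\end{proof}

Put $\kappa=35000$.

\begin{prop}\label{prop:thinmass}
In any quotient of $\Omega$ with more than one element, and for any $s\geq1$, the thin classes of size at most $s$ have total mass at most $\kappa\sqrt s$. The ramified classes have total mass at most $75$.
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop:hodge} to the unramified thin classes of size at most $s$, with $\lambda=150\sqrt s$. By Lemma~\ref{lem:good}, the remaining unramified components have $\gamma\geq(d-74-34800\sqrt s)b$. By Lemma~\ref{lem:RR}, they carry all but $75+34800\sqrt s$ of the mass. The second assertion follows directly from Lemmas~\ref{lem:good} and~\ref{lem:RR}.
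\end{proof}

Call a class \defi{minor} if its image in some quotient with more than one element (possibly $\Omega$ itself) is thin, and \defi{major} otherwise. Images of major classes are major. By Proposition~\ref{prop:thinmass}, a minor class satisfies
\begin{equation}\label{eq:minor}
m(A)\leq\kappa\sqrt{|A|}.
\end{equation}
We say that $A$ is \defi{dense over} its image $A_1$ in a proper quotient of $\Omega$ if $A$ makes up more than half of the preimage of $A_1$. Because $\Pi_0$ is transitive on $A$, a class that is not thin is dense over its image in some proper quotient.

\begin{prop}\label{prop:induction}
There is at most one major class, and the total mass $\mu(\Omega)$ of the minor classes is at most $11\kappa\sqrt n$.
\end{prop}

\begin{proof}
We induct on the quotients of $\Omega$, the one-point set being trivial. Suppose $A\neq A^*$ are major, with $|A|\leq|A^*|$. Then $A$ is dense over its image in some proper quotient. By induction $A^*$ has the same image, which is impossible for reasons of size.

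Let $k$ be the smallest size of a block with more than one element, and let $\Omega_1$ be a quotient with blocks of size $k$. The classes over minor classes of $\Omega_1$ have total mass $\mu(\Omega_1)\leq11\kappa\sqrt{n/k}$. Let $\mathcal B$ be the set of the remaining minor classes. They lie over a single class of $\Omega_1$, so $|\mathcal B|\leq k$.

If $k\leq8$, then \eqref{eq:minor} and Cauchy--Schwarz give
\[
\mu(\Omega)\leq11\kappa\sqrt{n/2}+\kappa\sqrt{8n}\leq11\kappa\sqrt n .
\]
If $k\geq9$, each class in $\mathcal B$ is of at least one of the following kinds.
\begin{enumerate}
\item It is thin. These classes have total mass at most $\kappa\sqrt n$.
\item It is dense over a minor class $A_2$. Then $|A_2|\leq2|A|/k$, so $m(A)\leq m(A_2)\leq\kappa\sqrt{2|A|/k}$. As $|\mathcal B|\leq k$, these classes have total mass at most $\kappa\sqrt{2n}$.
\item It is dense over a major class. Let $A$ be a smallest class of this kind, dense over the major class of a quotient $\Omega_3$. The other classes of this kind are too large to lie over that same class, so they lie over minor classes of $\Omega_3$. The total mass is at most $\kappa\sqrt n+\mu(\Omega_3)\leq\kappa\sqrt n+11\kappa\sqrt{n/k}$.
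\end{enumerate}
Altogether $\mu(\Omega)\leq(22/3+2+\sqrt2)\kappa\sqrt n\leq11\kappa\sqrt n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f$ be a rational multisection of degree $n$. Proposition~\ref{prop:criterion} shows that $n\geq2$. A major class is unique, so it is fixed by $A\mapsto A'$, and hence it is ramified by Proposition~\ref{prop:criterion}. Thus every class is minor or ramified. Propositions~\ref{prop:thinmass} and~\ref{prop:induction} give
\[
d=m(\Omega)\leq75+385000\sqrt n<4\cdot10^5\sqrt n .\qedhere
\]
\end{proof}

\begin{rem}\label{rem:small}
A rational multisection also satisfies $d\leq74+232(n-1)^{3/2}$. For instance, there is none of degree four when $d\geq1280$. Indeed, if $\Pi_0$ is transitive on $\Omega$, then the only class is ramified, and Lemma~\ref{lem:good} gives $d\leq74$. Otherwise, replace $\Omega$ by a smallest quotient on which $\Pi_0$ is intransitive. No class is then a union of components of the graph defined by an orbit $a$, so $\theta_{A,a}\geq1/n_a$. Now apply Lemma~\ref{lem:good} and Proposition~\ref{prop:hodge} to all unramified classes, with $\lambda^2=\sum n_a^3\leq(n-1)^3$.
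\end{rem}

\section{Rational double covers}\label{sec:double}

In this section $d\geq9$. We suppose that $\pi$ has a rational multisection of degree two, with branch curve $B$, and derive a contradiction. The notation of Sections~\ref{sec:covers}--\ref{sec:mono} is no longer in force. Points of the plane may be proper or infinitely near, and $E_x$ is the total exceptional divisor over a point $x$.

We use the following part of the classification of rational double planes (\cite{BB}; see \cite[Theorem 3.5]{DJR}). The curve $B$ has at most one nonrational component. If that component has genus at least $5$, then some pencil of rational curves cuts out a $g^1_2$ on it. In particular, $\Delta$ is not a component of $B$.

For a component $C$ of $B$, let $b$ be its degree, $g$ its geometric genus, and $c_x$ its multiplicity at $x$. Let $\mathcal T$ be the set of \emph{nonproper} points lying on both $C$ and $\Delta$, and put $z=|\mathcal T|$. Let $o$ be the sum of the multiplicities of $C$ at its proper singular points outside $\Delta$.

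\begin{lem}\label{lem:component}
Some component $C$ of $B$ satisfies
\begin{equation}\label{eq:z}
z\geq3b+g-1+\epsilon+o/2
\end{equation}
for a number $\epsilon>0$, with $\epsilon\geq4$ if $g>0$.
\end{lem}

\begin{proof}
Let $Y\to\PP^2$ be the canonical resolution of the double cover, and $\mathcal C$ its set of centers. We recall some facts from \cite[\S3]{DJR}. The branch curve $\hat B\subset Y$ is smooth. It consists of the strict transform of $B$ and some exceptional curves $E$ with $E^2$ even. Rationality gives $\hat B\cdot(\hat B+2K_Y)=-8$.

For such a curve $E$, the number $E\cdot(E+2K_Y)=-E^2-4$ is nonnegative unless $E^2=-2$. In that case, \cite[Lemma 3.2]{DJR} provides a center $x$ in the first neighborhood of the point that produced $E$, at which the strict transform of $B$ has multiplicity $c_x(B)\geq2$. Let $J$ be the set of these centers, one for each such $E$. For a component $C$ of $B$, regarded on $Y$, define
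\begin{align*}
\epsilon(C)&=-\tfrac12C\cdot(C+2K_Y)+\sum_{x\in J}\frac{c_x}{c_x(B)}\\
&=1-g+\tfrac32b-\tfrac12\sum_{x\in\mathcal C}c_x+\sum_{x\in J}\frac{c_x}{c_x(B)} .
\end{align*}
Then $\sum\epsilon(C)\geq4$. So either a rational component has $\epsilon>0$, or the nonrational component has $\epsilon\geq4$. Choose such a component.

By Proposition~\ref{prop:criterion}, the double cover induces $\Deltatilde\to\Delta$, which is \'etale. Hence $\hat B$, and therefore $C$, meets the strict transform $\Delta_Y$ with even multiplicity everywhere. A contact of order $2j$ gives at least $2j-1\geq j$ points of $\mathcal T\setminus\mathcal C$. Since $d\geq9$,
\[
|\mathcal T\setminus\mathcal C|\geq\tfrac12\Delta_Y\cdot C\geq3b+g-1+\epsilon+\tfrac12\sum_{x\in\mathcal C,\,x\notin\Delta}c_x-\sum_{x\in J}\frac{c_x}{c_x(B)} .
\]
The points of $J$ are nonproper. One outside $\Delta$ contributes at most $c_x/2$ to the last sum. One on $\Delta$ contributes at most $1$, and contributes only if it lies in $\mathcal T\cap\mathcal C$. This proves \eqref{eq:z}.
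\end{proof}

Fix this component. From now on we identify $C$ with its normalization $h\colon C\to\PP^2$ when we speak of line bundles and divisors on it. Put $\Lambda=h^{-1}(\Delta)_{\rm red}$ and $m_q=\ord_qh^*\Delta$.

\subsection{Deformations}
Let $V_j$ be the space of forms of degree $j$, and let $F\in V_d$ define $\Delta$. Consider the configurations consisting of two plane curves and an embedded resolution of their union. Those of a given numerical type form a variety with an action of $\mathrm{GL}_3$, and there are countably many types. Since $F$ is very general, generic smoothness shows that our configuration deforms equisingularly over an analytic neighborhood $T\subset V_d$ of $F$. By choosing the deformation over a slice and translating it, we make it locally $\mathrm{GL}_3$-equivariant.

Let $\mathcal Y\to T$ be obtained from $\PP^2\times T$ by blowing up some of the centers of the resolution, and let $Y'$ be its fiber over $F$. Let $\xi$ be a local section of the pullback of $T_{\mathcal Y}$ to $C$. Lift the $T$-component of $\xi$ to a vector field $\tilde\xi$ on the family of normalized curves. The \defi{normal component} $dh\wedge(\xi-dh(\tilde\xi))$ does not depend on the lift. It is a section of $K_C-K_{Y'}$, which is a subsheaf of $N=K_C+3H$. We use two observations.
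\begin{enumerate}
\item[(a)] If a vector field lifts through the blowups of a set of points $x$, then its normal component in $N$ vanishes on $\sum h^*E_x$.
\item[(b)] Let $D$ be a normal crossing divisor made of components of the total transform of $\Delta$. If $\xi$ is logarithmic along the corresponding family of divisors, then its normal component in $K_C-K_{Y'}$ vanishes at $q$ to order at least $\ord_qh^*D-1$.
\end{enumerate}
The first is the formula for $K_{Y'}$. For the second, choose $\tilde\xi$ tangent to the section traced out by $q$, and let $w$ be a coordinate at $q$. Both $\xi-dh(\tilde\xi)$ and $dh(w\partial_w)$ are sections of $h^*T_{Y'}(-\log D)$, so their wedge is divisible by the equation of $D$.

For $G\in V_d$, let $\partial_G$ be the constant vector field on $\PP^2\times T$ in the direction $G$, and let $\phi(G)\in H^0(C,N)$ be its normal component. Equivariance gives $\phi(F)=0$. For linear forms $\ell_0,\ell_1$ and $G\in V_{d-1}$, the twisted vector field
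\begin{equation}\label{eq:field}
\ell_0\partial_{\ell_1G}-\ell_1\partial_{\ell_0G}
\end{equation}
annihilates the equation of the universal curve of degree $d$. Its normal component is
\[
\sigma_p(G)=\ell_0\phi(\ell_1G)-\ell_1\phi(\ell_0G)\in H^0(C,N+H),
\]
where $p$ is the point $\ell_0=\ell_1=0$. Let $\Sigma$ be the span of all these sections.

\begin{lem}\label{lem:five}
We have $b\geq5$. If $h^0(K_C-H)\leq2$, then $\dim\Sigma\geq5$.
\end{lem}

\begin{proof}
Let $Z$ be the divisor of degree $z$ on $\Delta$ formed by the images of the points of $\mathcal T$. We claim that $\phi(G)=0$ implies that $G|_\Delta$ vanishes on $Z$. Take local coordinates $(x,y)$ with $\Delta=\{y=0\}$, and a branch $q$ of multiplicity $a<m_q$. Applying (b) to $\partial_G-G\partial_y$ shows that $h^*(G\,dx)$ vanishes to order at least $m_q-1$. Hence $G|_\Delta$ vanishes to order at least $\lceil m_q/a\rceil-1$. This is the number of points of $\mathcal T$ on the branch, and the claim follows.

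Thus $Z$ imposes at most $h^0(N)=3b+g-1<z$ conditions on $V_d$. By Serre duality on $\Delta$, the class $Z-3H$ is effective. So $h^0(\Delta,(d-4)H-Z)\leq h^0(\Delta,(d-7)H)$, and $Z$ imposes at least
\[
\binom{d-2}{2}-\binom{d-5}{2}=3d-12\geq15
\]
conditions on $V_{d-4}$. It imposes at least as many on $V_d$, so $3b+g-1\geq15$. This forces $b\geq5$.

Let $p$ be general, and let $\rho$ be the rank of $\sigma_p$. The forms $G\in V_{d-4}$ with $\sigma_p(\ell_0^i\ell_1^{3-i}G)=0$ for $0\leq i\leq3$ form a subspace of codimension at most $4\rho$. For such $G$, the quotient $\phi(\ell_0^i\ell_1^{4-i}G)/\ell_0^i\ell_1^{4-i}$ is independent of $i$, so it is a regular section of $N-4H=K_C-H$. If this section is zero, then $G$ vanishes on $Z$ by the claim. Hence $4\rho+2\geq15$, and $\rho\geq4$.

If $\dim\Sigma>\rho$, we are done. Otherwise the maps $\sigma_p\colon V_{d-1}\to\Sigma$ form a generically surjective matrix of linear forms in $p$. This matrix drops rank along $h(C)$, since every $\sigma_{h(q)}(G)$ vanishes at $q$. A nonzero maximal minor then shows that $\dim\Sigma\geq b\geq5$.
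\end{proof}

Let $c_1\geq c_2\geq c_3\geq1$ be the three largest multiplicities of the plane curve $C$. Choose points $x_1,x_2,x_3$ realizing them, with each point listed after its predecessors.

\begin{lem}\label{lem:three}
If $h^0(K_C-H)\leq2$, then $c_1+c_2+c_3\leq b+g-1-\epsilon$.
\end{lem}

\begin{proof}
If at least two of the $x_i$ are proper singular points outside $\Delta$, then $c_3\leq o/2$, and we discard $x_3$. Let $\xi$ be a linear combination of the fields \eqref{eq:field}. For each retained $x_i$ with $c_i\geq2$ in turn, require that $\xi$ be tangent to the section traced out by $x_i$, so that it lifts to the blowup. The lifts are tangent to the exceptional divisors and to the strict transform of the universal curve. So this requirement is two linear conditions at a proper point outside $\Delta$, none at a point of $\mathcal T$, and at most one otherwise.

Let $\sigma$ be the normal component of $\xi$. We claim that $\sigma$ vanishes on $\sum h^*E_x$, where $x$ runs over the union of $\mathcal T$ and the points just used. Over a proper point that we have blown up, $\xi$ lifts through the points of $\mathcal T$ with no further conditions, and (a) applies. Over any other point of $\Delta$, a branch $q$ of multiplicity $a$ appears in this divisor with coefficient $m_q-a\leq m_q-1$, and (b) applies.

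Finally, for each retained $x_i$ that lies in $\mathcal T$ or has $c_i=1$, impose one further zero on $\sigma$. We have imposed at most four conditions in all, so by Lemma~\ref{lem:five} they hold for some $\xi$ with $\sigma\neq0$. Counting zeros gives
\[
2g-2+4b\geq z+c_1+c_2+c_3-o/2 .
\]
Now use \eqref{eq:z}.
\end{proof}

One case needs a separate argument.

\begin{lem}\label{lem:lines}
If $g\geq5$, then $C$ has no point of multiplicity $b-2$.
\end{lem}

\begin{proof}
Suppose $p$ is such a point, which we may take to be proper. Then $5\leq g\leq b-2$. Blow up $p$ to obtain $\varrho\colon\mathbb F_1\to\PP^1$, with exceptional curve $E$ and fiber class $L$. Thus $C\cdot L=2$ and $C\cdot E=b-2$. Let $\iota\in\{0,1\}$ be the multiplicity of $\Delta$ at $p$, let $\Delta_1$ be its strict transform, and put $\delta=d-\iota\geq8$. Set
\[
\mathcal V=\varrho_*\OO(\Delta_1)=\bigoplus_{j=\iota}^d\OO(j),\qquad
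\mathcal N=N-E-\sum_{q\in\Lambda}(m_q-1)q .
\]
Since $\sum(m_q-1)\geq z$, inequality \eqref{eq:z} gives
\begin{equation}\label{eq:degN}
\deg\mathcal N\leq g-b-3-o/2 .
\end{equation}
If $\iota=0$, then $o\geq b-2\geq5$.

Let $W\subset V_d$ be the space of directions in which $p$ is stationary to first order. It is a subspace of $H^0(\mathcal V)$ of codimension $c\leq2-\iota$. By (a), $\phi$ gives a map $W\otimes\OO_C\to N-E$. By (b), this map sends the kernel of the evaluation $W\otimes\OO_C\to\OO_C(\Delta_1)$ into $\mathcal N$. By equivariance, $W$ contains the derivatives of $F$ along the stabilizer of $p$, and $\phi$ does not vanish on all of these.

\emph{Step 1: $\phi$ descends to $\mathcal V$ after a twist.} Let $\mathcal K$ and $\mathcal V_0$ be the kernel and image of $W\otimes\OO_{\PP^1}\to\mathcal V$. Then $h^1(\mathcal K)\leq c$, so the summands of $\mathcal K$ have degree at least $-c-1$. By \eqref{eq:degN}, $\deg\mathcal N<-2(c+1)$. Hence $\phi$ kills the pullback of $\mathcal K$ and descends to the pullback of $\mathcal V_0$.

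Since $H^1(\mathcal V_0)=0$, we have $h^0(\mathcal V/\mathcal V_0)\leq c$. If $\mathcal V/\mathcal V_0$ had positive rank, some surjection $\mathcal V\to\OO(j)$ with $j\leq c-1$ would kill $W$. This forces $\iota=0$, and the surjection depends only on $1$-jets at $p$. But if $p=(0:0:1)$ in coordinates $(y_0:y_1:y_2)$, then $W$ contains the three forms $y_i\,\partial F/\partial y_2$. Their $1$-jets at $p$ are independent because $F(p)\neq0$. So $\mathcal V/\mathcal V_0$ is torsion of length at most $c$. Multiplying by a binary form of degree $c$, we obtain a nonzero map
\[
\psi\colon\varrho^*\mathcal V|_C\longrightarrow N-E+cL,\qquad\psi(F)=0 .
\]

\emph{Step 2: an auxiliary section on $\Delta_1$.} The kernel $\mathcal M$ of $\varrho^*\mathcal V\to\OO(\Delta_1)$ is isomorphic to $\varrho^*\mathcal V'(-E)$, where $\mathcal V'=\bigoplus_{j=\iota}^{d-1}\OO(j)$. The map $\psi$ sends $\mathcal M|_C$ into $\mathcal N+cL$. It is nonzero on $\mathcal M|_C$, since $\mathcal M$ and $F$ generically span $\varrho^*\mathcal V$. We thus have a nonzero map
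\[
\varrho^*\mathcal V'|_C\longrightarrow\mathcal L:=\mathcal N+E+cL .
\]
By \eqref{eq:degN}, $\deg\mathcal L\leq g-3$, so the rank two bundle $(\varrho|_C)_*\mathcal L$ has a negative summand. Our map therefore factors as a nonzero map $\chi\colon\mathcal V'\to\OO(k)$, with $k\geq0$, followed by a map $\OO_C(kL)\to\mathcal L$. The latter has $\deg\mathcal L-2k$ zeros.

Along $\Delta_1$, the form $F$ is a section of $\mathcal M$. Applying $\chi$ gives a section $P$ of $\OO_{\Delta_1}(kL-E)$. It is nonzero: on a general fiber, the quotients of $F$ by its $\delta$ linear factors form a basis of the fiber of $\mathcal V'$. So $P$ has at most $k\delta$ zeros.

Let $q\in\Lambda$ with $h(q)\neq p$. Trivialize $\OO(\Delta_1)$ near $h(q)$, and choose a local section $v$ of $\varrho^*\mathcal V$ evaluating to $1$. Write $F_0$ for the evaluation of $F$. Then $F-F_0v$ is a section of $\mathcal M$ agreeing with $F$ at $h(q)$. Its image $-F_0\psi(v)$ vanishes to order at least $m_q$ in $N-E+cL$, so it vanishes at $q$ as a section of $\mathcal N+cL$. Hence either $P$ vanishes at $h(q)$, or $q$ is a zero of $\OO_C(kL)\to\mathcal L$. Therefore
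\[
\#(h(\Lambda)\setminus\{p\})\leq k\delta+\deg\mathcal L-2k\leq\tfrac\delta2\deg\mathcal L .
\]

\emph{Step 3: counting.} At most $\iota(b-2)$ points of $\Lambda$ map to $p$, and the image of $C$ in $\mathbb F_1$ has arithmetic genus $b-2$. Also $\#\Lambda=\deg\mathcal L+(d-3)b-2g+2-2c$. So
\[
\#(h(\Lambda)\setminus\{p\})\geq\#\Lambda-\iota(b-2)-(b-2-g)\geq\deg\mathcal L+(\delta-4)b-g .
\]
Together with Step 2 and $\deg\mathcal L\leq g<b$, this gives $(\delta-4)b<\delta b/2$. That contradicts $\delta\geq8$.
\end{proof}

It remains to contradict Lemma~\ref{lem:three}, which we do with two variants of Noether's inequality.

\begin{proof}[Proof of Theorem~\ref{thm:two}]
\emph{Suppose first that $g\leq4$.} Since $b\geq5$, we have $c_1\geq2$. As $h^0(C,H)\geq3$, we have $h^0(K_C-H)\leq\max(0,g-2)\leq2$. Lemma~\ref{lem:three} gives $c_1+c_2+c_3\leq b-1$, with strict inequality unless $g=4$. If $c_1=b-3$, then $g=4$ and $c_2=1$; but $c_2=1$ implies $g=2b-5$, which is odd. Hence $\mu=(b-c_1)/2\geq2$.

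Work on the canonical resolution $Y$, blown up further at $x_2$ if necessary, and let $M$ be the pushforward of a general free rational curve on the double cover. It is nef, and $(2K_Y+\hat B)\cdot M<0$. So $tK_Y+C$ is not $\mathbb Q$-effective for any rational $t\geq2$. From
\[
c_1K_Y+C\equiv(b-3c_1)H+\sum_x(c_1-c_x)E_x
\]
we get $b<3c_1$, that is, $c_1>\mu$. Then
\[
\mu K_Y+C\equiv(c_1-\mu)(H-E_{x_1}-E_{x_2})+(c_1-c_2)E_{x_2}+\sum_{x\neq x_1,x_2}(\mu-c_x)E_x
\]
shows that $c_3>\mu$. So $c_1+c_2+c_3>b$, a contradiction.

\emph{Now suppose that $g\geq5$.} Let $|P|$ be the pencil of rational curves given by the classification. Pass to a blowup $Y'$ of $\PP^2$ on which $C$ is smooth and $|P|$ has no base points, so that $C\cdot P=2$. By Lemma~\ref{lem:lines}, $e=H\cdot P\geq2$.

Every reducible fiber of $|P|$ contains a $(-1)$-curve whose intersection with $C$ is at most one. Contracting such curves repeatedly, we reach a Hirzebruch surface on which $C$ is still smooth. There $K+C\equiv(g-1)P$, by adjunction. So on $Y'$,
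\begin{equation}\label{eq:adjoint}
K_{Y'}+C\equiv(g-1)P+\sum_jE'_j ,
\end{equation}
where the $E_j'$ are effective and satisfy $E_j'^2=K_{Y'}\cdot E_j'=-1$ and $E_j'\cdot P=0$. Intersecting with $H$ gives $b-3\geq2g-2$. So $h^0(K_C-H)=0$, and Lemma~\ref{lem:three} applies.

As $e\geq2$, Noether's inequality gives three base points $x,x',x''$ of the pencil whose multiplicities have sum greater than $e$. The class $Q=H-E_x-E_{x'}-E_{x''}$ satisfies $Q^2=-2$, $Q\cdot K_{Y'}=0$ and $Q\cdot P\leq-1$. By Riemann--Roch, $\chi(Q+E_j')=Q\cdot E_j'$. The class $Q+E_j'$ has no sections because it is negative on $P$, and it has no $H^2$ because it is positive on $H$. Hence $Q\cdot E_j'\leq0$. Now \eqref{eq:adjoint} gives $Q\cdot C\leq1-g$, so
\[
c_1+c_2+c_3\geq b+g-1 .
\]
This contradicts Lemma~\ref{lem:three}.
\end{proof}

\begin{exmp}\label{ex:seven}
Let $\Delta$ be a very general septic, and let $\vartheta$ be an odd theta characteristic on it. Since $h^0(\OO_\Delta(2))=6$ is even, $\vartheta(-2)$ is a nontrivial $2$-torsion line bundle. By \cite[\S3]{AM}, the associated double cover $\Deltatilde\to\Delta$ is the discriminant cover of a standard conic bundle.

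The square of a nonzero section of $\vartheta$ is the restriction of a quartic form $B$, which is not a square. The curve $B=0$ does not consist of four concurrent lines, since each of them would meet $\Delta$ in at most four points, contrary to \eqref{eq:chen}. So the surface $w^2=B$ is rational. It induces the cover $\Deltatilde\to\Delta$, so the Brauer class of the conic bundle becomes unramified on it, and hence trivial. This conic bundle therefore has a rational multisection of degree two.
\end{exmp}

\end{document}
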